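\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Sc}{{\mathcal S}}
\newcommand{\Nc}{{\mathcal N}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\Ec}{{\mathcal E}}
\newcommand{\Gc}{{\mathcal G}}
\newcommand{\Jc}{{\mathcal J}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\Rc}{{\mathcal R}}
\newcommand{\Tc}{{\mathcal T}}
\newcommand{\Ac}{{\mathcal A}}
\newcommand{\ve}{{\mathbf e}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Stability of Dirac--Coulomb solitary waves]{Stability of Dirac--Coulomb solitary waves over exponentially long times}
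\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the Dirac equation in three space dimensions with a Coulomb self-interaction of small strength $\epsilon$. Its solitary waves are saddle points of the energy with infinite Morse index, so the usual route to orbital stability is closed. We prove that the wave bifurcating from the Choquard ground state is nevertheless orbitally stable in the energy space, under spherically symmetric perturbations, for times $\exp(\epsilon^{-1/20})$. The perturbation may be a fixed fraction of the wave, and no spectral or non-resonance assumption is made. The reason is that the charge carried by the negative energy states is an adiabatic invariant, which we prove for all symmetric data of bounded nonrelativistic energy. The low frequencies are treated by a gauge invariant normal form without small divisors. The high frequencies are resonant, and are controlled by a local decay estimate valid over exponentially long times.
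\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the nonlinear stability of the solitary waves of the Dirac--Coulomb equation
\begin{equation}\label{DC}
i\dot\psi=D\psi-\epsilon\bigl(|x|^{-1}*|\psi|^2\bigr)\psi,\qquad \psi(0)=\psi^0\in H^{1/2}(\R^3;\C^4),
\end{equation}
where $D=-i\alpha\cdot\nabla+\beta$ is the free Dirac operator and $0<\epsilon\ll1$. The equation describes a Dirac field bound by its own Newtonian potential, and it also serves as a polaron model \cite{CZ}. Multiplying $\psi$ by $\sqrt\epsilon$ removes the parameter, so small $\epsilon$ just means small charge.

On lengths of order $\epsilon^{-1}$ and times of order $\epsilon^{-2}$, equation \eqref{DC} reduces to the Choquard equation. The ground state of the latter gives rise to a solitary wave $e^{-i\omega t}\phi$ of \eqref{DC} with $\omega=1-\epsilon^2$. The Choquard ground state is stable because it minimizes the energy at fixed mass \cite{CL}, and the same argument works when $D$ is replaced by $|D|$ \cite{FJL}. It fails for \eqref{DC}, since the spectrum of $D$ is $(-\infty,-1]\cup[1,\infty)$. The positive and the negative energy components can grow together without violating any conservation law.

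For this reason the nonlinear stability of Dirac solitary waves is a long-standing problem. Most of the literature deals with spectral stability; see the monograph \cite{BC}, and \cite{CZ} for equation \eqref{DC}. Orbital stability is known for the one-dimensional massive Thirring model, where integrability supplies an extra conserved quantity \cite{PS}. Asymptotic stability has been obtained for some local nonlinearities, under assumptions on the spectrum of the linearization \cite{BCu,CPS}. We know of no unconditional nonlinear stability result for a translation invariant Dirac equation in three dimensions, even on long finite time scales.

Here we prove such a result. A spherically symmetric solution starting at a small distance $d_0$ from the orbit of $\phi$ remains at distance $O(d_0+T_\epsilon^{-1})$ for $|t|\le T_\epsilon=\exp(\epsilon^{-1/20})$ (Theorem \ref{stab}). The distance is measured in the energy norm, and the smallness required of $d_0$ does not depend on $\epsilon$. The role of the extra conserved quantity is played by an adiabatic invariant, which is close to the charge of the negative energy component (Theorem \ref{freeze}).

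The starting point is an idea of Bambusi and Sacchetti \cite{BS}, introduced for the Gross--Pitaevskii equation with a multiple well potential. They merge a cluster of nearly equal frequencies into a single one and move the splitting into the perturbation. By gauge invariance, the divisor of a monomial then depends only on the variables outside the cluster. The coupling terms can thus be removed up to an exponentially small error, whatever the resonances inside the cluster. We apply this to two clusters of continuous spectrum, the edges of $\sigma(D)$ at $+1$ and $-1$. A gauge invariant monomial moving $q$ particles from one edge to the other has divisor $2q$.

This does not suffice, because the rest of the spectrum is resonant. For example, two particles of energy $1$ can turn into particles of energies $-1$ and $3$. Moreover, data in the energy space have high frequency components which are not exponentially small. The main new step is Theorem \ref{decay}: up to an exponentially small error, any bounded solution is the sum of a low frequency part and of a part which is square integrable in time in a weighted space. The terms not removed by the normal form are quadratic in the second part, so their total effect is small.

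Averaging over one fast frequency goes back to \cite{Ne,BGG}. It was combined with frequency cutoffs in \cite{MS} and, for the nonrelativistic limit of the Klein--Gordon equation, in \cite{Pa}. Normal forms and dispersive estimates were used together in \cite{BM}. In the proof of Theorem \ref{decay} we integrate incoming waves from the past and outgoing waves from the future, as in \cite{En,Ta,KTV}. The estimate is in the spirit of the long time Strichartz estimates of \cite{Do}.

Section \ref{results} contains the setting and the statements, and Section \ref{proofs} the proofs. The solitary wave is constructed in Appendix \ref{appA}. Three technical lemmas are proved in Appendix \ref{appB}.

\section{Main results}\label{results}

\subsection{Linear theory}

Let $p=-i\nabla$ and
\[
\alpha_j=\begin{pmatrix}0&\sigma_j\\ \sigma_j&0\end{pmatrix},\qquad
\beta=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
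\]
with $\sigma_j$ the Pauli matrices. Put $E=|D|=\sqrt{1+p^2}$ and $P_\pm=\frac12(1\pm D/E)$. The norm and the scalar product of $L^2$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$.

\begin{hypothesis}\label{hyp}
The initial datum belongs to the space $\Sc\subset L^2$ of the spinors
\[
\psi(x)=\begin{pmatrix}f(r)\,\zeta\\ i g(r)\,r^{-1}(\sigma\cdot x)\,\zeta\end{pmatrix},\qquad r=|x|,\quad\zeta=\begin{pmatrix}1\\0\end{pmatrix},
\]
with $f,g$ complex valued.
\end{hypothesis}

This is the usual notion of spherical symmetry for Dirac spinors \cite[Sect.~4.6]{Th}. On $\Sc$ the operator $D$ acts by $(f,g)\mapsto(f+g'+2g/r,\,-f'-g)$. The orthogonal projector $\Pi$ onto $\Sc$ commutes with $D$, with functions of $|p|$ and with functions of $|x|$. If $u,u'\in\Sc$, then $u^*u'$ is radial.

Fix a smooth radial function $0\le\chi\le1$, equal to $1$ for $|k|\le1/2$ and to $0$ for $|k|\ge1$, and write $\chi_\mu=\chi(p/\mu)$. We say that $u$ has \emph{frequency at most} $\rho$ if $\hat u(k)=0$ for $|k|>\rho$.

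\subsection{The nonlinear system: function spaces and local existence}

The energy space is $X=\Sc\cap H^{1/2}$. We use the norms
\[
\|u\|_X=\|E^{1/2}u\|,\qquad \|u\|_{X_s}=\|\jx^su\|_X,\qquad
\|u\|_Y^2=\|u\|^2+\epsilon^{-2}\langle|D-1|u,u\rangle ,
\]
where $\jx=\sqrt{1+|x|^2}$ and $|s|\le1$. As is well known, $\|u\|_{X_s}$ is equivalent to $\|\jx^sE^{1/2}u\|$.

The $Y$-norm is the energy norm at the scale of the solitary wave. Its formal limit, after rescaling, is the $H^1$ norm of the upper component. Since $|D-1|=(E-1)P_++(E+1)P_-$, for $\epsilon,\kappa\le1$ we have
\begin{equation}\label{norms}
\|u\|_X\le\|u\|_Y,\qquad\|P_-u\|\le\epsilon\|u\|_Y,\qquad\|(1-\chi_\kappa)u\|_X\le C\epsilon\kappa^{-1}\|u\|_Y .
\end{equation}
The letter $C$ stands for positive constants independent of $\epsilon$ and $t$.

Put $\Nc(u_1,u_2,u_3)=(|x|^{-1}*u_1^*u_2)\,u_3$ and $\Nc(u)=\Nc(u,u,u)$. The real differential of $\Nc(u)$ is denoted by $\Nc'(u)$.

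\begin{lemma}\label{tri}
If $s_0,\dots,s_3\ge0$ and $s_0+\dots+s_3\le1$, then for $u_j\in X$
\[
\|\Nc(u_1,u_2,u_3)\|_{X_{s_0}}\le C\prod_{j=1}^3\|u_j\|_{X_{-s_j}} .
\]
\end{lemma}

The proof is in Appendix \ref{appB}. In particular $\Nc$ is a smooth map from $X$ to $X$. Hence \eqref{DC} has a unique local solution in $C(\,\cdot\,;X)$, which exists as long as $\|\psi(t)\|_X$ stays bounded. It conserves the charge $N(\psi)=\|\psi\|^2$ and the energy
\[
H(\psi)=\langle D\psi,\psi\rangle-\frac\epsilon2\Pc(\psi),\qquad
\Pc(\psi)=\iint\frac{|\psi(x)|^2|\psi(y)|^2}{|x-y|}\,dx\,dy .
\]

\subsection{The nonlinear system: solitary waves}

Let $Q>0$ be the radial ground state of
\[
-\tfrac12\Delta Q+Q=(|x|^{-1}*Q^2)Q .
\]
We use two published facts. First, $Q$ is smooth, decays exponentially, and minimizes $\frac12\|\nabla f\|^2-\frac12\Pc(f)$ under the constraint $\|f\|=\|Q\|$ \cite{Li}. Second, put
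\[
L_-=-\tfrac12\Delta+1-|x|^{-1}*Q^2,\qquad L_+f=L_-f-2Q\,\bigl(|x|^{-1}*(Qf)\bigr).
\]
Then $L_+$ has no nonzero radial function in its kernel \cite{Le}.

\begin{theorem}\label{wave}
For small $\epsilon$ and $\omega=1-\epsilon^2$ there is $\phi\in X\cap H^{3/2}$ with $D\phi-\epsilon\Nc(\phi)=\omega\phi$, such that $\epsilon^{-3/2}\phi(x/\epsilon)\to(Q\zeta,0)$ in $H^{1/2}$ as $\epsilon\to0$. It has the following properties.
\begin{itemize}
\item[i.] $C^{-1}\le\|\phi\|\le\|\phi\|_Y\le C$ and $\|P_-\phi\|_Y\le C\epsilon$.
\item[ii.] If $\mathbb L=D-\omega-\epsilon\Nc'(\phi)$, then $\dist_X(z,\R\, i\phi)\le C\epsilon^{-2}\|\mathbb Lz\|_{H^{-1/2}}$ for $z\in X$.
\item[iii.] There is $M>0$, independent of $\epsilon$, such that for $z\in X$
\[
\|z\|_Y^2-\epsilon^{-1}\re\langle\Nc'(\phi)z,z\rangle+M|\langle\phi,z\rangle|^2\ge C^{-1}\|z\|_Y^2 .
\]
\end{itemize}
\end{theorem}

The existence of such waves is known, see \cite{CZ,CS}. Appendix \ref{appA} gives a short proof which also yields i--iii.

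\subsection{The nonlinear system: adiabatic invariance and stability}

Put $T_\epsilon=\exp(\epsilon^{-1/20})$ and $N_-(\psi)=\|P_-\psi\|^2$. The first result does not require the datum to be close to a solitary wave.

\begin{theorem}\label{freeze}
For every $R_0>0$ there are $\epsilon_*,C>0$ with the following property. Let $\epsilon<\epsilon_*$, and let $\psi^0\in X$ satisfy $\|\psi^0\|_Y\le R_0$. Then the solution of \eqref{DC} exists for $|t|\le T_\epsilon$, and for these times
\[
\|\psi(t)\|_Y\le C,\qquad |N_-(\psi(t))-N_-(\psi^0)|\le C\epsilon^{2+1/20}.
\]
\end{theorem}

Note that $\epsilon^2$ is the size of the binding energy of the wave. To state the main result, let $\delta(u)=\inf_\theta\|u-e^{i\theta}\phi\|_Y$.

\begin{theorem}\label{stab}
There are $\epsilon_*,\delta_*,C>0$ with the following property. Let $\epsilon<\epsilon_*$, and let $\psi^0\in X$ satisfy $\delta(\psi^0)\le\delta_*$. Then the solution of \eqref{DC} exists for $|t|\le T_\epsilon$, and for these times
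\[
\delta(\psi(t))\le C\bigl(\delta(\psi^0)+T_\epsilon^{-1}\bigr).
\]
\end{theorem}

\begin{remark}
Charge conjugation maps \eqref{DC} to the equation with the opposite, electrostatic, sign of the interaction. The theorems therefore hold for that equation too, for the conjugate symmetry class and the wave of frequency $-\omega$.
\end{remark}

\begin{remark}
We prove nothing for infinite times or for non-symmetric perturbations, and the exponent $1/20$ has not been optimized. Hypothesis \ref{hyp} enters essentially in Lemma \ref{tri}: it forces the potential to decay away from a fixed point, wherever the charge is.
\end{remark}

\section{Proof of the main results}\label{proofs}

Throughout this section
\[
n=\lceil\epsilon^{-1/20}\rceil,\qquad\mu=n^{-2},\qquad\kappa=n^{-5},
\]
so that $\epsilon\le Cn^{-20}$ and $T_\epsilon\le e^n$. We fix a radius $R\ge1$. Constants may depend on $R$, and $\epsilon$ is small depending on $R$.

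\subsection{Hamiltonian formalism}

We regard $\Sc$ as a real Hilbert space. Gradients and Poisson brackets are defined by
\[
dF(u)z=2\re\langle\nabla F(u),z\rangle,\qquad\{F,G\}=dF[-i\nabla G].
\]
Then \eqref{DC} reads $\dot\psi=-i\nabla H(\psi)$. A function $F$ is \emph{gauge invariant} if $F(e^{i\theta}u)=F(u)$, which is equivalent to $\{F,N\}=0$.

As in \cite{BS}, we collapse each cluster to a single frequency. Write $H=H_0+H_1+H_2$, where
\begin{align*}
H_0&=\langle(P_+-P_-)\psi,\psi\rangle=N-2N_-,\\
H_1&=K+W,\qquad K=\langle\chi_\mu(E-1)(P_+-P_-)\psi,\psi\rangle,\quad W=-\tfrac\epsilon2\Pc(\chi_\mu\psi).
\end{align*}
The remaining part has gradient
\begin{equation}\label{H2}
\nabla H_2=m\psi-\epsilon\bigl(\Nc(\psi)-\chi_\mu\Nc(\chi_\mu\psi)\bigr),\qquad m=(1-\chi_\mu)(E-1)(P_+-P_-).
\end{equation}

\subsection{Admissible polynomials and the homological equation}

The normal form has to keep track of frequency supports and of spatial decay. Put $\|u\|_*=\|\langle\mu x\rangle^{-1/2}u\|$, so that
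\begin{equation}\label{star}
\|u\|_*\le\|u\|,\qquad\|u\|_*\le\mu^{-1/2}\|u\|_{X_{-1/2}} .
\end{equation}
By duality and interpolation, a Fourier multiplier with symbol $b$ has norm at most $C\sup(|b|+\mu|\nabla b|)$ with respect to $\|\cdot\|_*$.

\begin{definition}\label{adm}
Let $F$ be a real homogeneous polynomial of degree $d\ge4$ on $\Sc$. Write its symmetric $d$-linear form as $\re\langle u_1,f(u_2,\dots,u_d)\rangle$, so that $\nabla F(u)=\frac d2f(u,\dots,u)$. We call $F$ \emph{admissible} if:
\begin{itemize}
\item[i.] $F$ is gauge invariant;
\item[ii.] $F(u)$ depends only on the restriction of $\hat u$ to $|k|\le\mu$;
\item[iii.] if each $u_j$ has frequency at most $\rho_j$, then $f(u_2,\dots,u_d)$ has frequency at most $\rho_2+\dots+\rho_d$;
\item[iv.] there is a finite constant, the best one being denoted by $|F|$, such that
\[
|\re\langle u_1,f(u_2,\dots,u_d)\rangle|\le|F|\,\|u_1\|_*\|u_2\|_*\prod_{j\ge3}\|u_j\| .
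\]
\end{itemize}
\end{definition}

By symmetry and \eqref{star}, condition iv implies that $\|f(u_2,\dots,u_d)\|$ is bounded by $|F|$ times the product of the norms of the arguments. Any one or two of these norms may be taken to be $\|\cdot\|_*$.

\begin{lemma}\label{alg}
The polynomial $W$ is admissible and $|W|\le C\epsilon\mu$. If $F,G$ are admissible of degrees $d,d'$, then so are $\{F,G\}$, $\{F,K\}$ and $\{F,N_-\}$, with
\[
|\{F,G\}|\le dd'|F||G|,\qquad|\{F,K\}|\le Cd\mu^2|F|,\qquad|\{F,N_-\}|\le Cd|F| .
\]
\end{lemma}

\begin{proof}
Conditions i--iii for $W$ are clear. Rescaling $x$ by $\mu$ reduces iv to the case $\mu=1$ and produces the factor $\mu$. For $\mu=1$ it follows from Lemma \ref{tri}, because $\chi_1$ maps $\jx^sL^2$ to $X_{-s}$.

The form of $\{F,G\}$ is the symmetrization of $\frac12dd'\re\langle f(\cdots),-ig(\cdots)\rangle$. The observation preceding the lemma gives iv, wherever the two distinguished arguments are placed. The gradient of $\{F,G\}$ is a combination of the compositions $f(ig(\cdots),\cdots)$ and $g(if(\cdots),\cdots)$, which gives iii. Conditions i and ii are clear.

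Finally $\{F,\langle b(p)\psi,\psi\rangle\}=dF[-ib(p)\psi]$, and the multiplier bound gives the last two estimates.
\end{proof}

\begin{lemma}\label{hom}
For admissible $F$ there are admissible polynomials $\bar F$ and $\Ac F$ of the same degree, depending linearly on $F$, such that
\[
\{H_0,\Ac F\}=\bar F-F,\qquad\{\bar F,N_-\}=0,\qquad|\Ac F|\le C|F| .
\]
\end{lemma}

\begin{proof}
Let $\tau_\theta=P_++e^{i\theta}P_-$ and
\[
\bar F=\frac1{2\pi}\int_0^{2\pi}F\circ\tau_\theta\,d\theta,\qquad
\Ac F=\frac1{4\pi}\int_0^{2\pi}\theta\,F\circ\tau_\theta\,d\theta .
\]
For gauge invariant $G$ we have $\{H_0,G\}=2\{G,N_-\}=-2\partial_\theta(G\circ\tau_\theta)|_{\theta=0}$. Integration by parts gives the identities. The map $\tau_\theta$ is unitary and is bounded for $\|\cdot\|_*$. Only two arguments in iv carry that norm, so $C$ does not depend on the degree.
\end{proof}

\subsection{Normal form construction}

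\begin{theorem}\label{nf}
There is a function $J=N_-+J'$, where $J'$ is a sum of admissible polynomials $J'_d$ of degrees $d\le2n+2$, such that:
\begin{itemize}
\item[i.] $\sum_dd^3R^d|J'_d|\le C\epsilon$;
\item[ii.] on the ball $\|u\|_Y\le R$, the function $J'$ and its first two differentials with respect to the $Y$-norm are bounded by $C\epsilon^2/n$;
\item[iii.] on the ball $\|u\|\le R$, the function $\{J,H_0+H_1\}$ and its differential are bounded by $e^{-5n}$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\lambda$ be a formal parameter. Let $\mathfrak g$ be the space of the sums $F=\sum_{j=1}^n\lambda^j\sum_{d\le2j+2}F_{j,d}$, with $F_{j,d}$ admissible of degree $d$. We compute modulo $\lambda^{n+1}$ and put
\[
[F]=\sum_{j,d}a^j|F_{j,d}|,\qquad a=e^6R^2 .
\]
Then $\sum_{j,d}d^3R^d|F_{j,d}|\le C[F]$. By Lemma \ref{alg}, $\mathfrak g$ is a Lie algebra containing $\lambda W$, and
\begin{gather*}
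[\{F,G\}]\le Cn^2[F][G],\qquad[\{F,\lambda K\}]\le Cn\mu^2[F],\\
[\{F,H_0\}]=2[\{F,N_-\}]\le Cn[F].
\end{gather*}

For $G\in\mathfrak g$ let $\ad_G=\{\,\cdot\,,G\}$. Then
\[
e^{\ad_G}(H_0+\lambda H_1)=H_0+\lambda K+\{H_0,G\}+\lambda W+\Psi(G),
\]
where
\[
\Psi(G)=\sum_{l\ge2}\frac{\ad_G^lH_0}{l!}+\sum_{l\ge1}\frac{\ad_G^l(\lambda H_1)}{l!}\in\mathfrak g .
\]
We solve $G=\Ac(\lambda W+\Psi(G))$ by iteration, starting from $0$. The coefficient of $\lambda^j$ in $\Psi(G)$ involves only lower coefficients of $G$, so the iteration stabilizes. If $[G]\le C_1\epsilon\mu$, then
\[
[\Psi(G)]\le C\bigl(n^3[G]+n\mu^2+n^2\epsilon\mu\bigr)[G]\le\epsilon\mu
\]
for small $\epsilon$. Hence this ball is invariant for a suitable $C_1$, and the solution satisfies $[G]\le C\epsilon\mu$.

By Lemma \ref{hom}, $e^{\ad_G}(H_0+\lambda H_1)$ commutes with $N_-$. Since $e^{-\ad_G}$ preserves brackets,
\[
J(\lambda)=e^{-\ad_G}N_-=N_-+\sum_{j=1}^n\lambda^jJ_j
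\]
commutes with $H_0+\lambda H_1$ modulo $\lambda^{n+1}$. We take $J=J(1)$. We have
\[
J(\lambda)-N_-=-dG[iP_-\psi]+J'',\qquad[J'']\le Cn^3\epsilon^2\mu^2=C\epsilon^2/n .
\]
In particular $[J(\lambda)-N_-]\le C\epsilon$, which gives i. In the term $dG[iP_-\psi]$ one argument carries $P_-$ and gains a factor $\epsilon$ by \eqref{norms}. This term is therefore $O(\epsilon^2\mu)$ in the sense of ii, and ii follows.

Finally, $\{J,H_0+H_1\}=\{J_n,H_1\}$ exactly. This polynomial has degree at most $2n+4$, and the norms of its homogeneous parts add up to at most $Cna^{-n}$. On $\|u\|\le R$ it is thus bounded, together with its differential, by $Cn^2R^{2n+4}a^{-n}\le e^{-5n}$.
\end{proof}

\subsection{Coupling with the high frequencies}

The function $J$ controls the charge of the negative component. To control its energy as well, put
\[
\Ec(\psi)=\langle(1-\chi_1)EP_-\psi,\psi\rangle .
\]
Quadratic forms which are functions of $D$ commute with each other. Hence, by \eqref{H2},
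\begin{align}
\{J,H_2\}&=dJ'[-im\psi]+\epsilon\,dJ\bigl[i\Nc(\psi)-i\chi_\mu\Nc(\chi_\mu\psi)\bigr],\label{R1}\\
\{\Ec,H\}&=\epsilon\,d\Ec[i\Nc(\psi)] .\label{R2}
\end{align}
The right hand sides are polynomials on $X$. Along a solution, $\dot J=\{J,H\}$ and $\dot\Ec=\{\Ec,H\}$. For the quadratic terms this is justified by $e^{itD}\psi\in C^1(\,\cdot\,;X)$, and for $J'$ by Definition \ref{adm}.ii.

\begin{lemma}\label{coup}
Let $\Rc$ be either \eqref{R1} or \eqref{R2}.
\begin{itemize}
\item[i.] If $\|u\|_X\le R$, then $|d^2\Rc(u)[w,w']|\le C\epsilon n^2\|w\|_{X_{-1/2}}\|w'\|_{X_{-1/2}}$.
\item[ii.] If $v\in X$ has frequency at most $4n^{-4}$, then $\Rc(v)=0$ and $d\Rc(v)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
i. We must bound multilinear forms in which two arguments are $w,w'$ and the others are $u$. Note that $\chi_\mu$ has norm $O(\mu^{-1/2})$ on $X_{\pm1/2}$.

In the first term of \eqref{R1} we may replace $m$ by $m\chi_{2\mu}$, which is bounded for $\|\cdot\|$ and $\|\cdot\|_*$. Theorem \ref{nf}.i and \eqref{star} then give the bound, with constant $C\epsilon\mu^{-1}=C\epsilon n^2$.

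In the contribution of $J'$ to the second term we estimate both $\nabla J'$ and the cubic factor in $L^2$. For the former we use Theorem \ref{nf}.i and the observation after Definition \ref{adm}, and for the latter Lemma \ref{tri} with $s_0=0$. Each of $w,w'$ costs at most $\mu^{-1/2}$.

The remaining terms have the form $\epsilon\re\langle b(p)u_0,i\Nc(u_1,u_2,u_3)\rangle$, possibly with factors $\chi_\mu$ inserted, where $b$ is a fixed symbol of order at most $1$. We use the duality between $H^{-1/2}$ and $H^{1/2}$ together with Lemma \ref{tri}. We take $s_j=1/2$ for the two slots occupied by $w,w'$ and $s_j=0$ for the others.

ii. For any two functions $A,B$,
\[
d\{A,B\}(v)w=d^2A(v)[w,-i\nabla B(v)]+d^2B(v)[w,i\nabla A(v)] .
\]
Take $A=J$ and $B=H_2$. By \eqref{H2}, $\nabla H_2(v)=0$, and the differential of $\nabla H_2$ at $v$ annihilates all functions of frequency at most $\mu/4$. By Definition \ref{adm}.iii, $\nabla J(v)$ has frequency at most $4(2n+1)n^{-4}\le\mu/4$. So the bracket and its differential vanish at $v$.

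For $A=\Ec$ and $B=H$, we have $\nabla\Ec(v)=0$, and $\nabla H(v)$ has frequency at most $1/2$. The conclusion is the same.
\end{proof}

\subsection{Local decay of the high frequencies}

In this subsection $\psi$ is a solution on $[0,T]$, with $T\le e^n$ and $\|\psi(t)\|_X\le R/2$. We put
\[
h=\sup_{0\le t\le T}\|(1-\chi_\kappa)\psi(t)\|_X .
\]
Time norms are taken on $[0,T]$.

\begin{theorem}\label{decay}
One can write $\psi=v+w$, where $v(t)$ has frequency at most $4n^{-4}$, $\|v(t)\|_X\le R$, and
\[
\int_0^T\|w(t)\|_{X_{-1/2}}^2\,dt\le Cn^6h^2+e^{-10n}.
\]
\end{theorem}

The proof uses two lemmas, both proved in Appendix \ref{appB}. The first provides a Green operator which, unlike the retarded one, is bounded for sources that do not decay in time.

\begin{lemma}\label{green}
There is a linear operator $\Gc$, acting on $\Sc$-valued functions of $t\in[0,T]$, such that:
\begin{itemize}
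\item[i.] $(1-\chi_\kappa)\psi=\psi_{\rm free}+\epsilon\Gc\Nc(\psi)$, with $\|\psi_{\rm free}\|_{L^2X_{-1/2}}\le Cn^3h$;
\item[ii.] $\|\Gc F\|_{L^\infty L^2}\le Cn^{11}\|\jx F\|_{L^\infty L^2}$;
\item[iii.] $\|\Gc F\|_{L^2X_{-1/2}}\le Cn^7\|F\|_{L^2X_{1/2}}$;
\item[iv.] if $F(t)$ has frequency at most $\rho$ for all $t$, then $\Gc F(t)$ has frequency at most $\rho+\kappa$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{tree}
Let $\Tc$ be a real trilinear map on a Banach space, with $7R^2\|\Tc\|\le e^{-8}$, and let $\|v_0\|\le R/2$. Define
\[
v_j=\sum_{j_1+j_2+j_3=j-1}\Tc(v_{j_1},v_{j_2},v_{j_3}),\qquad v=\sum_{j=0}^nv_j .
\]
Then $\|v\|\le R$, and $\varrho=v_0+\Tc(v,v,v)-v$ satisfies $\|\varrho\|\le e^{-7n}$ for large $n$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{decay}]
Apply Lemma \ref{tree} in $L^\infty X$, with
\[
v_0=\chi_\kappa\psi,\qquad\Tc(u_1,u_2,u_3)=\epsilon\chi_1\Gc\Nc(u_1,u_2,u_3).
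\]
By Lemma \ref{green}.ii and Lemma \ref{tri} with $s_0=1$, we have $\|\Tc\|\le C\epsilon n^{11}\ll1$. By Lemma \ref{green}.iv and induction, $v_j$ has frequency at most $(3j+1)\kappa$. So $v$ has frequency at most $4n^{-4}$, and the factor $\chi_1$ in $\Tc(v,v,v)$ can be dropped.

By Lemma \ref{green}.i, the difference $w=\psi-v$ satisfies
\[
w=\psi_{\rm free}+\epsilon\Gc\bigl(\Nc(\psi)-\Nc(v)\bigr)+\varrho .
\]
Lemma \ref{tri} gives $\|\Nc(\psi)-\Nc(v)\|_{X_{1/2}}\le C\|w\|_{X_{-1/2}}$. Therefore
\[
\|w\|_{L^2X_{-1/2}}\le Cn^3h+C\epsilon n^7\|w\|_{L^2X_{-1/2}}+Ce^{n/2}e^{-7n},
\]
and the middle term can be absorbed in the left hand side.
\end{proof}

\begin{corollary}\label{drift}
For $F=J$ and for $F=\Ec$,
\[
|F(\psi(T))-F(\psi(0))|\le C\epsilon n^8h^2+e^{-3n}.
\]
\end{corollary}

\begin{proof}
By Lemma \ref{coup} and Taylor's formula at $v(t)$, we have $|\Rc(\psi(t))|\le C\epsilon n^2\|w(t)\|_{X_{-1/2}}^2$. Integrate in time using Theorem \ref{decay}. By Theorem \ref{nf}.iii, the term $\{J,H_0+H_1\}$ contributes at most $e^{-4n}$.
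\end{proof}

The equation is autonomous, so the corollary holds on any interval of length at most $e^n$. Below we consider positive times; negative times are treated in the same way.

\subsection{End of the proofs}

Put
\[
\Jc_0=3N_-+\Ec,\qquad\Jc=3J+\Ec=\Jc_0+3J' .
\]
Since $E+1\le3+(1-\chi_1)E\le3(E+1)$, we have
\begin{equation}\label{flip}
\langle|D-1|u,u\rangle\le\langle(D-1)u,u\rangle+2\Jc_0(u)\le5\langle|D-1|u,u\rangle .
\end{equation}
Thus adding $2\Jc_0$ to the energy reverses the sign of its negative part.

\begin{proof}[Proof of Theorem \ref{freeze}]
Let $F=N+\epsilon^{-2}(H-N+2\Jc_0)$. By \eqref{flip},
\[
\|u\|_Y^2-\frac1{2\epsilon}\Pc(u)\le F(u)\le5\|u\|_Y^2 .
\]
Kato's inequality $|x|^{-1}\le\frac\pi2|p|$ gives $\Pc(u)\le\frac\pi2N(u)\langle|p|u,u\rangle$. Moreover $\epsilon^{-1}|p|\le b+3b^{-1}\epsilon^{-2}(E-1)$ for $1\le b\le\epsilon^{-1}$. Taking $b=1+5R_0^2$, we obtain
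\[
F(u)\ge\tfrac12\|u\|_Y^2-C_0\qquad\text{if }N(u)\le R_0^2,
\]
where $C_0$ depends only on $R_0$. Choose $R$ so that $(R/4)^2\ge2(5R_0^2+C_0+1)$.

Suppose that $\|\psi(t)\|_Y\le R/2$ on $[0,T]$, with $T\le T_\epsilon$. By \eqref{norms}, $h\le C\epsilon n^5$. By Corollary \ref{drift}, $J$ and $\Ec$ vary by at most $C\epsilon^3n^{18}+e^{-3n}\le C\epsilon^2n^{-2}$. By Theorem \ref{nf}.ii, $N_-$ varies by at most $C\epsilon^2/n$. Hence $F$ varies by $O(1/n)$, and $\|\psi(t)\|_Y\le R/4$ on $[0,T]$. A continuity argument concludes the proof.
\end{proof}

For Theorem \ref{stab} we fix $R\ge2\|\phi\|_Y+2$, independent of $\epsilon$. We first show that $\phi$ is almost a critical point of $\Jc$ at fixed charge.

\begin{lemma}\label{crit}
We have $\|(1-\chi_\kappa)\phi\|_X\le e^{-6n}$. Moreover there is a real $\nu=O(1/n)$ such that
\[
\|2\epsilon^{-2}\nabla\Jc(\phi)-\nu\phi\|_X\le e^{-4n}.
\]
\end{lemma}

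\begin{proof}
Let $\mathbf 1_>$ be the projector onto $|k|>n^{-7}$. Put
\[
v_0=(1-\mathbf 1_>)\phi,\qquad\Tc=\epsilon\mathbf 1_>(D-\omega)^{-1}\Nc .
\]
Then $\phi=v_0+\Tc(\phi,\phi,\phi)$, and $\|\Tc\|\le C\epsilon n^{14}\ll1$ on $X$. The function $v$ of Lemma \ref{tree} has frequency at most $(2n+1)n^{-7}\le\kappa/2$. It satisfies $\|\phi-v\|_X\le\frac12\|\phi-v\|_X+e^{-7n}$, and the first claim follows.

By Lemma \ref{coup}, the differentials of \eqref{R1} and \eqref{R2} vanish at $v$, and so they are $O(e^{-6n})$ at $\phi$. Together with Theorem \ref{nf}.iii this gives
\[
|d\{\Jc,H\}(\phi)w|\le Ce^{-5n}\|w\|_X .
\]

Let $y=\nabla\Jc(\phi)$, which belongs to $X$ because $\phi\in H^{3/2}$. By gauge invariance, $\{\Jc,H\}=\{\Jc,H-\omega N\}$. The gradient of $H-\omega N$ vanishes at $\phi$, so for $w\in\Sc\cap H^{3/2}$
\[
d\{\Jc,H\}(\phi)w=2\re\langle y,-i\mathbb Lw\rangle=2\re\langle\mathbb L(iy),w\rangle .
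\]
Hence $\|\mathbb L(iy)\|_{H^{-1/2}}\le Ce^{-5n}$. Theorem \ref{wave}.ii gives $\dist_X(y,\R\phi)\le C\epsilon^{-2}e^{-5n}$, which proves the estimate for some real $\nu$. Pairing it with $\phi$ yields
\[
\nu\|\phi\|^2=\epsilon^{-2}\bigl(2\Jc_0(\phi)+3\,dJ'(\phi)\phi\bigr)+O(e^{-4n}).
\]
This is $O(1/n)$ by Theorem \ref{wave}.i and Theorem \ref{nf}.ii.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Consider the gauge invariant function
\[
\Lc=\epsilon^{-2}(H-\omega N+2\Jc)-\nu N+M\bigl(N-N(\phi)\bigr)^2 .
\]
By Lemma \ref{crit}, $\|\nabla\Lc(\phi)\|_X\le e^{-4n}$. The $4$-linear form of $\epsilon^{-1}\Pc$ is bounded in the $Y$-norm, uniformly in $\epsilon$, by Kato's inequality and $\epsilon^{-1}|p|\le1+3\epsilon^{-2}(E-1)$. Using \eqref{flip} and Theorem \ref{nf}.ii, we get for $\|z\|_Y\le1$
\begin{align*}
\Lc(\phi+z)-\Lc(\phi)\ge{}&\|z\|_Y^2-\epsilon^{-1}\re\langle\Nc'(\phi)z,z\rangle+4M(\re\langle\phi,z\rangle)^2\\
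&-C\bigl(n^{-1}+\|z\|_Y\bigr)\|z\|_Y^2-2e^{-4n}.
\end{align*}
In the same way, $\Lc(\phi+z)-\Lc(\phi)\le C\|z\|_Y^2+2e^{-4n}$.

Given $u$ with $\delta(u)$ small, choose $\theta$ minimizing $\|e^{-i\theta}u-\phi\|$ and put $z=e^{-i\theta}u-\phi$. Then $\langle\phi,z\rangle$ is real. By Theorem \ref{wave}.i, $\theta$ is within $C\delta(u)$ of a phase which is optimal for the $Y$-norm, so $\delta(u)\le\|z\|_Y\le C\delta(u)$. By Theorem \ref{wave}.iii there is $\delta_1\in(0,1)$, independent of $\epsilon$, such that
\begin{equation}\label{lyap}
C^{-1}\delta(u)^2-2e^{-4n}\le\Lc(u)-\Lc(\phi)\le C\delta(u)^2+2e^{-4n}\qquad\text{if }\delta(u)\le\delta_1 .
\end{equation}

Let $T\le T_\epsilon$ be such that $\bar\delta=\sup_{[0,T]}\delta(\psi(t))\le\delta_1$. By \eqref{norms} and Lemma \ref{crit}, $h\le C\epsilon n^5\bar\delta+e^{-6n}$. Since $H$ and $N$ are conserved, Corollary \ref{drift} gives for $0\le t\le T$
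\[
|\Lc(\psi(t))-\Lc(\psi^0)|\le C\epsilon n^{18}\bar\delta^2+e^{-2n}\le Cn^{-2}\bar\delta^2+e^{-2n}.
\]
Together with \eqref{lyap}, this yields $\bar\delta\le C(\delta(\psi^0)+e^{-n})$. For $\delta_*$ and $\epsilon$ small the right hand side is less than $\delta_1/2$. By continuity the solution exists, and satisfies this bound, up to time $T_\epsilon$.
\end{proof}

\appendix

\section{Proof of Theorem \ref{wave}}\label{appA}

\emph{The limit problem.} We follow the argument of \cite{We}. Since $Q>0$, we have $L_-\ge0$ with kernel spanned by $Q$. Since $Q$ is a constrained minimizer, $L_+\ge0$ on $Q^\perp$. By scaling, $Q_1=2Q+x\cdot\nabla Q$ satisfies $L_+Q_1=-2Q$, and $\langle Q,Q_1\rangle=\frac12\|Q\|^2$.

Suppose that a radial $f\perp Q$ satisfies $\langle L_+f,f\rangle=0$. Then $L_+f=cQ$ for some constant $c$. Pairing with $Q_1$ gives $c=0$, so $f=0$ by \cite{Le}. The forms of $L_\pm$ are compact perturbations of that of $1-\frac12\Delta$. Hence, for $M$ large and all radial $f=f_1+if_2$,
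\begin{equation}\label{coer}
\langle L_+f_1,f_1\rangle+\langle L_-f_2,f_2\rangle+M|\langle Q,f\rangle|^2\ge C^{-1}\|f\|_{H^1}^2 .
\end{equation}

\emph{Rescaling.} Let $\tilde u(x)=\epsilon^{-3/2}u(x/\epsilon)$ and $B=\epsilon^{-1}\alpha\cdot p+\epsilon^{-2}(\beta-1)$. The equation for $\phi$ becomes $(B+1)\tilde\phi=\Nc(\tilde\phi)$, and $\|u\|_Y^2=\langle(1+|B|)\tilde u,\tilde u\rangle$. The symbol of $B$ has eigenvalues $\epsilon^{-2}(\pm\sqrt{1+\epsilon^2k^2}-1)$. Therefore
\[
|B+1|\ge C^{-1}(1+|B|),\qquad1+|B|\ge C^{-1}\sqrt{1+p^2}.
\]
Put $S_\epsilon=(B+1)^{-1}$ and $A_\epsilon=(1+|B|)^{-1/2}$. As $\epsilon\to0$,
\[
S_\epsilon\to S_0=\frac{1+\beta}2\Bigl(1+\frac{p^2}2\Bigr)^{-1},\qquad A_\epsilon\to A_0=S_0^{1/2},
\]
in the norm of operators from $L^2$ to $H^{1/2}$. Indeed, the symbols converge locally uniformly, and after multiplication by $\langle k\rangle^{1/2}$ they are bounded by $C(\langle k\rangle^{-1/2}+\epsilon^{1/2})$.

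\emph{Existence and i.} Identify $Q$ with $(Q\zeta,0)$. By Lemma \ref{tri}, $\Nc'(Q)$ maps $X$ to $X_1$, which embeds compactly in $L^2$. So $1-S_0\Nc'(Q)$ is a compact perturbation of the identity on $X$. An element of its kernel has the form $((f_1+if_2)\zeta,0)$ with $L_+f_1=L_-f_2=0$. The kernel is thus $\R\,iQ$.

The spinors with $f,g$ real form a subspace of $X$ which is invariant under $S_\epsilon$ and $\Nc$. On this subspace $1-S_0\Nc'(Q)$ is invertible. The implicit function theorem gives a solution of $\tilde\phi=S_\epsilon\Nc(\tilde\phi)$ converging to $Q$ in $X$. The equation shows that $\phi\in H^{3/2}$ and $\|\phi\|_Y\le C\|\Nc(\tilde\phi)\|\le C$. On the negative spectral subspace $|B|\ge2\epsilon^{-2}$, so $\|P_-\phi\|_Y\le C\epsilon$.

\emph{Proof of ii.} The operator $1-S_\epsilon\Nc'(\tilde\phi)$ converges in norm to $1-S_0\Nc'(Q)$, and it annihilates $i\tilde\phi$. It is therefore bounded below, uniformly in $\epsilon$, on a fixed complement of $\R\,iQ$. Hence
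\[
\dist_X(\tilde z,\R\,i\tilde\phi)\le C\|(1-S_\epsilon\Nc'(\tilde\phi))\tilde z\|_X\le C\|(B+1-\Nc'(\tilde\phi))\tilde z\|_{H^{-1/2}} .
\]
Undoing the rescaling gives ii.

\emph{Proof of iii.} With $\tilde z=A_\epsilon y$ we have $\|z\|_Y=\|y\|$, and the left hand side of iii equals
\[
\|y\|^2-\re\langle\Nc'(\tilde\phi)A_\epsilon y,A_\epsilon y\rangle+M|\langle\tilde\phi,A_\epsilon y\rangle|^2 .
\]
This quadratic form on $\Sc$ converges in norm as $\epsilon\to0$. Its limit is the squared norm of the lower component of $y$, plus the left hand side of \eqref{coer} with $(f\zeta,0)=A_0y$. The limit is coercive, and iii follows. \qed

\section{Technical lemmas}\label{appB}

\begin{proof}[Proof of Lemma \ref{tri}]
Let $s=s_0+s_3$ and $\Phi=|x|^{-1}*u_1^*u_2$. The density is radial, so by Newton's theorem
\[
|\Phi|\le\Phi^\sharp,\qquad|\nabla\Phi|\le\frac{\Phi^\sharp}{|x|},\qquad
\Phi^\sharp(x)=\int\frac{|u_1(y)||u_2(y)|}{\max(|x|,|y|)}\,dy .
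\]
The function $r\mapsto\langle r\rangle^s/r$ is decreasing, and $s-1\le-s_1-s_2$. Hence
\[
\frac{\jx^s}{\max(|x|,|y|)}\le\frac{\langle y\rangle^s}{|y|}\le\Bigl(1+\frac1{|y|}\Bigr)\langle y\rangle^{-s_1-s_2}.
\]
By Kato's inequality, $b=\jx^s\Phi$ satisfies
\[
|b|+|x||\nabla b|\le C\|u_1\|_{X_{-s_1}}\|u_2\|_{X_{-s_2}} .
\]
Multiplication by $b$ is then bounded on $L^2$ and, by Hardy's inequality, on $H^1$. By interpolation it is bounded on $H^{1/2}$. Apply this to $\jx^{-s_3}u_3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tree}]
The term $v_j$ is a sum over the ternary trees with $j$ internal vertices, and there are at most $7^j$ of them. Each tree contributes at most $\frac R2(R^2\|\Tc\|)^j$. So the trees of order $j$ contribute at most $\frac R2e^{-8j}$ in total. The remainder $\varrho$ is a sum over distinct trees of order greater than $n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{green}]
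\emph{Construction.} Let $\ve$ run over the six vectors $\pm\ve_1,\pm\ve_2,\pm\ve_3$, and write $x_\ve=\ve\cdot x$ and $k_\ve=\ve\cdot k$. Using a smooth partition of unity on the sphere, write $1-\chi(k/\kappa)=\sum_\ve\gamma_\ve(k)$, where $\gamma_\ve$ is supported in $\{k_\ve\ge|k|/2\ge\kappa/4\}$ and $|\nabla\gamma_\ve|\le C/\kappa$. Put
\[
\Gamma_\ve=\gamma_\ve(p)P_++\gamma_{-\ve}(p)P_-,\qquad U(t)=e^{-itD}.
\]
Then $\sum_\ve\Gamma_\ve=1-\chi_\kappa$ and $\|\Gamma_\ve u\|_X\le C\|(1-\chi_\kappa)u\|_X$. On the range of $\Gamma_\ve$, the component along $\ve$ of the group velocity $\pm k/E$ is at least $\kappa/5$.

Let $\varphi\ge0$ be a Schwartz function with integral $1$ and with $\hat\varphi$ supported in $[-1,1]$. Put
\[
\eta^\ve_-(x)=\int_{\kappa x_\ve}^\infty\varphi,\qquad\eta^\ve_+=1-\eta^\ve_- .
\]
We express $\eta_-^\ve\Gamma_\ve\psi(t)$ by Duhamel's formula from time $0$, and $\eta_+^\ve\Gamma_\ve\psi(t)$ by Duhamel's formula from time $T$. This gives the identity in i, with
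\begin{align*}
\psi_{\rm free}(t)&=\Pi\sum_\ve\Bigl(\eta^\ve_-U(t)\Gamma_\ve\psi(0)+\eta^\ve_+U(t-T)\Gamma_\ve\psi(T)\Bigr),\\
\Gc F(t)&=i\Pi\sum_\ve\Bigl(\eta^\ve_-\int_0^t-\,\eta^\ve_+\int_t^T\Bigr)U(t-s)\Gamma_\ve F(s)\,ds .
\end{align*}
The Fourier transforms of $\eta^\ve_\pm$ are supported in $|k|\le\kappa$, which gives iv. The operators $\Pi$ and $\eta^\ve_\pm$ are uniformly bounded for the norms $X_s$, and $E^{1/2}$ commutes with $U(t)\Gamma_\ve$. So it is enough to prove i and iii without $\Pi$ and $\eta_\pm^\ve$, and with $\|\jx^su\|$ in place of $\|u\|_{X_s}$.

\emph{The estimate in i.} We use local smoothing as in \cite{KPV,KSS}. Let $u=e^{-itE}f$, with $\hat f$ supported in the support of $\gamma_\ve$. At fixed transverse frequency, change variables from $k_\ve$ to $E(k)$ and apply Plancherel's theorem in $t$. This gives
\[
\sup_{x_\ve}\int_\R\int_{\R^2}|u|^2\,dx^\perp dt\le C\kappa^{-1}\|f\|^2 .
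\]
We use this bound for $|x_\ve|\le T$, and conservation of the $L^2$ norm for $|x_\ve|>T$. The result is
\begin{equation}\label{smooth}
\int_0^T\|\jx^{-1/2}u\|^2dt\le C\kappa^{-1}\log(2+T)\|f\|^2\le Cn^6\|f\|^2 .
\end{equation}
The negative energy part is treated identically. This proves i.

\emph{Proof of iii.} By \eqref{smooth} and its dual, for any intervals $I,I'\subset[0,T]$ the operator $F\mapsto\int_IU(t-s)\Gamma_\ve F(s)\,ds$ has norm at most $Cn^6$ from $L^2(I;\jx^{-1/2}L^2)$ to $L^2(I';\jx^{1/2}L^2)$.

As in \cite{CK}, bisect $[0,T]$ repeatedly until the intervals have length at most $1$. This splits the triangle $\{s<t\}$ into $O(n)$ generations of squares $I\times I'$, plus triangles of side at most $1$. Within one generation the intervals $I$ are disjoint, and so are the intervals $I'$. Each generation therefore contributes $Cn^6$. The small triangles contribute $O(1)$ by unitarity. The region $\{s>t\}$ is symmetric.

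\emph{Proof of ii.} It suffices to show that for $t\ge1$
\begin{equation}\label{kernel}
\|\eta_-^\ve U(t)\Gamma_\ve f\|+\|\eta_+^\ve U(-t)\Gamma_\ve f\|\le C\kappa^{-2}t^{-1}\|\jx f\| ,
\end{equation}
since integration in time then gives the constant $C\kappa^{-2}n=Cn^{11}$. We treat $\eta_-^\ve u$, where $u=e^{-itE}\gamma_\ve(p)P_+f$. The other three terms differ only by signs.

Let $V(k)=\max(k_\ve/E(k),\kappa/5)$. This function is Lipschitz, and it equals $k_\ve/E$ on the support of $\gamma_\ve$. Thus
\[
\|(tV(p)-x_\ve)u\|=\|x_\ve\gamma_\ve(p)P_+f\|\le C\kappa^{-1}\|\jx f\| .
\]
Let $0\le\vartheta_0\le1$ be smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Put $\vartheta=\vartheta_0(10x_\ve/(\kappa t))$. Since $\|[V(p),e^{i\xi x_\ve}]\|\le C|\xi|$ and $\widehat{\vartheta_0'}\in L^1$, we have $\|[V(p),\vartheta]\|\le C/(\kappa t)$. On the support of $\vartheta$ we have $x_\ve\le\kappa t/10$. Therefore
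\[
\frac{\kappa t}{10}\|\vartheta u\|^2\le\langle(tV(p)-x_\ve)\vartheta u,\vartheta u\rangle\le C\kappa^{-1}\|\jx f\|\,\|\vartheta u\| .
\]
Finally $0\le\eta_-^\ve\le\vartheta+C(\kappa^2t)^{-1}$, and \eqref{kernel} follows.
\end{proof}

\end{document}
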